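\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\let\kappa=\varkappa
\let\eps=\varepsilon
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\kk{\Bbbk}
\def\nn{\mathfrak n}
\def\HH{\mathrm H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mHom}{\mu Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\tr}[1]{\langle #1\rangle}

\newtheorem*{mainthm}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\thesubsection}{\arabic{subsection}}

\begin{document}

\title{Aspherical Lagrangian submanifolds in $\R^8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A $k$-sheeted covering $\widetilde Q\to Q$ and a Hermitian line bundle $\ell$ on $\widetilde Q$
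determine a bundle of $k$-tori over $Q$. Its fibre over a point is the product of the unit circles
of $\ell$ at the preimages of that point. If $Q=\Sigma$ is a closed non-orientable surface with
$\chi(\Sigma)\le 0$, the covering is the orientation covering, and $\deg\ell=e$, we get an
orientable aspherical $4$-manifold $M(\Sigma,e)$. The connected triple covering of the circle gives
the mapping torus $F_3$ of the cyclic permutation of the factors of $T^3$. Let also $F_4$ be the
mapping torus of the automorphism of $T^3$ that cyclically permutes the generators of the lattice
$\langle a_0,a_1,a_2,a_3\mid a_0+a_2=a_1+a_3\rangle$.

\begin{mainthm}
Let $L$ be a closed connected orientable aspherical $4$-manifold admitting a Lagrangian embedding
into $(\R^8,\omega_0)$. Then either $\pi_1(L)$ is the product of $\Z$ and an orientable
Poincar\'e duality group of dimension three, or $L$ is homotopy equivalent to $M(\Sigma,e)$ with
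$e$ even, to $F_3$, or to $F_4$. The last case does not occur if the embedding is monotone.

Conversely, the manifolds $M(\Sigma,e)$ with $e$ even, the manifold $F_3$, and the products
$S^1\times Y$ with $Y$ a closed orientable $3$-manifold have monotone Lagrangian embeddings
into $(\R^8,\omega_0)$.
\end{mainthm}

This falls short of a complete classification up to homotopy equivalence in two respects. We do not
know whether the single manifold $F_4$ has a non-monotone Lagrangian embedding (see
Remark~\ref{klein}). And whether a three-dimensional Poincar\'e duality group must be a manifold
group is Wall's question, which we do not address.

The embeddings are thin tubes of a familiar kind (cf.\ \cite{ALP}). Let $\mathcal V$ be the direct
image of $\ell$ on $Q$, where $\dim Q+k=4$, and suppose that $(TQ\otimes\C)\oplus\mathcal V$ is
trivial. By Gromov's $h$-principle \cite{EM}, $Q$ has an exact isotropic immersion into $\R^8$ with
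symplectic normal bundle $\mathcal V$. Generically it is an embedding, since $\dim Q\le3$. Its
neighbourhood is modelled on $T^*Q\oplus\mathcal V$ with the Liouville form
$p\,dq+\frac12\sum r_i^2\theta_i$, where $r_i$ and $\theta_i$ are the norm and a connection form of
$\ell$ on the $i$-th sheet. If the curvatures on the $k$ sheets add up to zero, then the torus bundle
$$
\{p=0,\ r_1=\dots=r_k=\delta\}
$$
is Lagrangian. On the fibres its Liouville class is a positive multiple of the Maslov class.
The discrepancy is a class of size $O(\delta^2)$ coming from $Q$, and we remove it by replacing
$\{p=0\}$ with the graph of a closed form. The hypotheses are obvious for $S^1\times Y$ and $F_3$.
For $M(\Sigma,e)$, take the curvature proportional to an area form reversed by the deck involution,
and note that $c_1(T\Sigma\otimes\C)+c_1(\mathcal V)=e$ in $\HH^2(\Sigma;\Z)=\Z/2$.

The rest of the paper shows that there are no further examples. The question which manifolds are
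Lagrangian in $\R^{2n}$ goes back to Gromov~\cite{Gro}. For surfaces it was settled by
Givental~\cite{Gi} and Shevchishin~\cite{Sh}. Fukaya~\cite{Fu} and Irie~\cite{Ir} proved that an
aspherical spin Lagrangian carries a loop of Maslov index two whose centraliser has finite index,
so that a {\it finite cover\/} is homotopy equivalent to a product with the circle. Related results
are in \cite{Vi}, \cite{Da}, \cite{EK} and, most recently, \cite{Li}. For $n=3$ the
Fukaya--Irie theorem forces $L$ itself to be a product. For $n=4$ it leaves infinitely many
finite quotients of products undecided, among them Seifert fibrations with multiple torus fibres.
Such quotients can behave unexpectedly: Nemirovski~\cite{N} showed that the Klein bottle $K^n$,
doubly covered by $S^{n-1}\times S^1$, is not Lagrangian in $\R^{2n}$ for even~$n$.

Our obstruction is arithmetic. Microlocal sheaves provide a curved deformation of the group ring
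of $\pi_1(L)$ defined over $\Z$, and the leading term $W$ of its curvature is a central element.
A non-trivial matrix factorisation of $W$ that survives the deformation is incompatible with the
displaceability of $L$. A fibre of multiplicity divisible by $p$ produces such a factorisation in
characteristic~$p$.

\subsection{The potential of an aspherical Lagrangian}
\label{pot}
Let $L\subset\R^{2n}$ be a closed connected orientable aspherical Lagrangian and put
$\pi=\pi_1(L)$. The dimension is arbitrary until \S\ref{groups}. Shifting $L$ by a small closed
form and rescaling, we make the Liouville class integral. (If $L$ is monotone, rescaling
suffices.) By a {\it twisted group ring\/} of $\pi$ we mean a ring with a $\Z$-basis indexed by
$\pi$, in which the product of the basis elements $g$ and $g'$ is $\pm gg'$. Signs in
$A_\infty$-algebras are such that, for a curved dg algebra, equation~(\ref{mc}) below reads
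$m_0+db+b^2=\kappa$.

\begin{prop}
\label{def}
There are a twisted group ring $A$ of $\pi$, homomorphisms $\nu:\pi\to\Z$ and $\lambda:\pi\to2\Z$
equal to non-zero multiples of the Maslov and Liouville classes, and a strictly unital curved
$A_\infty$-structure $m_j=\sum_{r\ge0}T^rm_{j,r}$ on $A[[T]]$ with the following properties.
\begin{itemize}
\item[(i)] $m_{0,0}=0$ and $m_{2,0}$ is the product of $A$.
\item[(ii)] Give $g\in\pi$ degree $2\nu(g)$ and weight $\lambda(g)$. Then $m_{j,r}$ raises degree
by $2-j$ and weight by $r$. In particular, $m_j=0$ for odd $j$.
\item[(iii)] Let $\kk$ be a commutative ring and $V$ a free $\Z/2$-graded $\kk$-module of finite
rank. If an odd element $b\in T\,(\End V\otimes A)[[T]]$ satisfies
\begin{equation}
\label{mc}
\textstyle\sum_j m_j(b,\dots,b)=\kappa\cdot1,\qquad\kappa\in\kk[[T]],
\end{equation}
then $T^N\cdot1$ is exact for the twisted differential $m_1^b$, for some $N$.
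\end{itemize}
\end{prop}

The proof is given in \S\ref{defproof}, after a review of the necessary sheaf theory
in \S\ref{sheaves}.

Since $m_1=0$, property (iii) with $b=0$ shows that $m_0\ne0$. Write
$$
m_0=-T^\alpha W+O(T^{\alpha+1}),\qquad W=\textstyle\sum n_g\,g\ne0 .
$$
We call $W$ the {\it potential}. By (ii), we have $\nu=1$ and $\lambda=\alpha$ on its support, so
$\alpha$ is positive and even. The $A_\infty$-relation with one input shows that $W$ is central.
Hence its support lies in the subgroup $\Delta\subset\pi$ of elements with finite conjugacy classes.
(This is the counterpart of Fukaya's argument in~\cite{Fu}.) The homomorphism
$$
\eps=\lambda-\alpha\nu:\pi\to\Z
$$
is called the {\it excess}. It defines a grading on $A$ and vanishes on the support of $W$.
It vanishes identically if $L$ is monotone or if $b_1(L)=1$.

A {\it matrix factorisation\/} will be an odd element $d\in\End V\otimes A$ of excess zero such
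that $d^2=W-c$ for some $c\in\kk$. The cohomology $E(d)$ of $\End V\otimes A$ with respect to
$[d,\,\cdot\,]$ is a $\kk$-algebra graded by parity and by excess.

\begin{lem}
\label{mf}
Suppose that
\begin{itemize}
\item[a)] every even central element of $E(d)$ of positive excess is zero;
\item[b)] every odd $\kk$-linear derivation of $E(d)$ of positive excess is inner.
\end{itemize}
Then $E(d)=0$. In particular, $E(d)=0$ if it is concentrated in excess zero.
\end{lem}

\begin{lem}
\label{two}
Suppose that $\eps=0$ and that $\sum n_g$ is even. Let $H\supset\Delta$ be a subgroup of finite
index in $\pi$ such that the ring $\HH^*(H;\F_2)$ is generated in degree one. Then the class
$\sum n_g[g]\in\HH_1(H;\F_2)$ is non-zero.
\end{lem}

Both lemmas are proved in \S\ref{mfproof}. The first will rule out multiple fibres in
\S\ref{cone}, and the second will deal with flat manifolds in \S\ref{mainproof}.

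\subsection{Sheaves and microsheaves}
\label{sheaves}
Put $X=\R^n\times\R$, with coordinates $(q,t)$ and dual coordinates $(\xi,\tau)$. A {\it sheaf\/}
is an object of the unbounded derived dg category of sheaves of abelian groups; see \cite{KS}, and
\cite[\S2]{KL} for this setting. The translate of a sheaf or a set $F$ by $u$ along the $t$-axis
is denoted by $F\tr u$.

We may assume $L\subset T^*\R^n$ real analytic, with periods in $m\Z$. It lifts to a compact
embedded Legendrian in the part $\{\tau>0\}$ of $S^*(\R^n\times\R/m\Z)$. Let
$\Lambda_0\subset S^*X$ be the preimage of this lift. After rescaling, $m$ is an even integer so
large that a shift by $2$ is small enough for (S2) below. The Legendrian
$\Lambda=\bigcup_j\Lambda_0\tr{2j}$ is a covering of $L$ with group~$\Z$. Call a sheaf on $X$
{\it admissible\/} if its microsupport at infinity lies in $\Lambda$ and its support has bounded
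projection to $\R^n$. We need four known facts.

\smallskip
(S1) {\it Microsheaves\/} (\cite[Part 10]{Gu}, \cite{Jin}). Microsheaves on $\Lambda$ form a
locally constant stack whose fibre is the derived category of abelian groups. Its monodromy along
a loop is the shift by the Maslov index, up to sign. We write $\mHom$ for morphisms of microsheaves
on $\Lambda$, and also for morphisms between the microlocalisations of sheaves along~$\Lambda$.

\smallskip
(S2) {\it Doubling\/} (\cite[Part 11]{Gu}, \cite{NS}, \cite[\S4]{KL}). Every microsheaf on
$\Lambda_0$ is the microlocalisation along $\Lambda_0$ of an admissible sheaf whose microsupport at
infinity lies in $\Lambda_0\cup\Lambda_0\tr2$. The construction is local on the base, so it applies
on the covering $X$ of $\R^n\times\R/m\Z$.

\smallskip
(S3) {\it Cone topology\/} (\cite[\S3.5 and Proposition 5.2.3]{KS}). Choose an integer $a$ with
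$|\xi|\le a\tau$ on $\Lambda$ and put $C=\{t\ge a|q|\}\subset X$. Sheaves with microsupport in
$\{|\xi|\le a\tau\}$ are the same as sheaves for the topology formed by the open sets $U$ with
$U-C\subset U$. In this model, restriction from $U$ to $U-v$ defines a chain map from $F$ to its
translate $v_*F$ for every $v\in C$. These maps are strictly natural in $F$, commute with
translations, and compose additively in~$v$.

\smallskip
(S4) {\it The Sato--Sabloff triangle\/} (\cite{Ike}, \cite[\S4]{KL}). For admissible $F$ and
$F'$, the map
$$
\Hom(F,F'\tr j)\longrightarrow\Hom(F,F'\tr{j+1})
$$
is a quasi-isomorphism if $j$ is even. If $j$ is odd, microlocalisation identifies its cone with
$\mHom(F,F'\tr{j+1})$. The references assume compact supports. Our statement is a direct summand
of theirs, applied to the direct images with proper supports on $\R^n\times\R/2\Z$.

\subsection{Proof of Proposition~\ref{def}}
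\label{defproof}
{\it The ring $A$.} Lift the universal covering of $L$ to a map $u:\widetilde L\to\Lambda_0$.
As $\widetilde L$ is contractible, the pull-back of the stack (S1) is trivial. Let $P$ be the image
under $u_!$ of an object of rank one. By adjunction,
$$
A:=\textstyle\bigoplus_j\HH^*\mHom(P,P\tr{2j})
$$
is a free abelian group with one generator for each deck transformation $g\in\pi$. This generator
is an isomorphism $P\to P\tr{-\lambda(g)}[2\nu(g)]$, where $\pm\lambda$ is the Liouville class and
$\pm2\nu$ is the Maslov class. The latter is even because $L$ is orientable. Thus $A$ is a twisted
group ring. In what follows, a morphism $F\to F\tr j$ has weight $-j$, and all constructions
respect degree and weight.

\smallskip
{\it An algebra over $\Z[T]$.} Let $G$ be the sheaf obtained from $P$ by (S2), represented by a
homotopically injective complex for the cone topology. The dg algebra
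$$
B=\textstyle\bigoplus_{j\in\Z}\Hom(G,G\tr j)
$$
contains the central element $T:G\to G\tr1$ of weight $-1$ given by (S3). Let $D$ be an integer
larger than the diameter of the projection of the support of $G$ to $\R^n$. Put
$v_\pm=(\pm D,0,\dots,0,aD)\in C$ and $N=2aD$. Since $v_++v_-=(0,N)$, the bimodule map
$T^N:B\to B$ factors through the bimodule $\bigoplus_j\Hom(G,(v_+)_*G\tr j)$. This bimodule is
acyclic because the supports are disjoint. Hence
\begin{equation}
\label{nil}
T^N=0\quad\text{in the derived category of $B$-bimodules over }\Z[T].
\end{equation}
(This is a form of Tamarkin's displacement argument~\cite{Ta}.) Replace $B$ by a semifree
resolution over $\Z[T]$, which preserves (\ref{nil}), and put $\bar B=B/TB$.

\smallskip
{\it The special fibre.} We claim that there is an isomorphism of algebras
\begin{equation}
\label{fibre}
\HH^*(\bar B)\cong\textstyle\bigoplus_j\HH^*\mHom(G,G\tr{2j}).
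\end{equation}
Additively this is (S4). To compare the products, let $\mathcal T$ be the triangulated category
generated by all $G\tr j$, and let $\mathcal N$ be the subcategory generated by those with odd $j$.
Consider two exact functors on $\mathcal T$. The first is microlocalisation along $\Lambda$.
The second takes $F$ to the even-weight part of
$\bigl(\bigoplus_j\Hom(G,F\tr j)\bigr)\otimes^{\mathbf L}_{\Z[T]}\Z$, a module over the
even-weight part of $\bar B$. Both commute with $\tr2$ and annihilate $\mathcal N$, so both factor
through $\mathcal T/\mathcal N$. The cone $G'$ of $G\tr{-1}\to G$ is isomorphic to $G$ in this
quotient, and it is right orthogonal to $\mathcal N$ by (S4). Hence the morphisms from $G$ to
$G\tr{2j}$ in the quotient are $\HH^*\Hom(G,G'\tr{2j})$. By (S4) again, the two functors identify
the endomorphism algebra of $G$ in the quotient with the two sides of~(\ref{fibre}).

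\smallskip
{\it The curved algebra.} The microlocalisation of $G$ contains $P$ as a direct summand. By
(\ref{fibre}), there is a semifree $\bar B$-module $\bar J$, a homotopy retract of $\bar B$, such
that $\bar{\mathcal A}=\End_{\bar B}(\bar J)$ has cohomology algebra $A$. Let $J$ be the
$T$-adic completion of the free $B$-module on the same generators. Lift the differential of
$\bar J$ to a derivation $\nabla$ of $J$ by lifting its values on the generators. Then
$$
\mathcal A=\End_B(J)\cong\bar{\mathcal A}[[T]]
$$
is a curved dg algebra with differential $[\nabla,\,\cdot\,]$ and curvature
$\nabla^2\in T\mathcal A$. (We take sums of homogeneous maps and complete $T$-adically.)

The complex $\bar{\mathcal A}$ is a homotopy retract of a complex of free abelian groups, and its
cohomology is free. So it contracts onto $A$. Choose a contraction that satisfies the usual side
conditions and represents $1\in A$ by the identity. Homotopy transfer \cite[\S5.4]{FOOO} gives a
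strictly unital structure on $A[[T]]$ with properties (i) and (ii). It also gives a unital curved
$A_\infty$-morphism $A[[T]]\to\mathcal A$ that is a quasi-isomorphism modulo~$T$.

\smallskip
{\it Property\/} (iii). Let $\rho:\widetilde B\to B$ be a semifree resolution of the bimodule $B$
over $\Z[T]$. By (\ref{nil}), the map $T^N\rho$ is null-homotopic. Consider the curved
$\mathcal A$-bimodule $\mathcal M=\Hom_B(J,J\mathbin{\widehat\otimes}_B\widetilde B)$. The induced
map $\rho_*:\mathcal M\to\mathcal A$ is a quasi-isomorphism modulo $T$, and $T^N\rho_*$ is
null-homotopic as a map of bimodules. Modulo $T$ all our complexes are torsion-free over $\Z$, so
these statements survive the completed tensor product with $\End V$.

A solution $b$ of (\ref{mc}) maps to a solution $b'$ in $\End V\mathbin{\widehat\otimes}\mathcal A$
with the same scalar $\kappa$. Twisting by $b$ and $b'$ turns the extensions of $A[[T]]$,
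$\mathcal A$ and $\mathcal M$ into complexes. The two maps to $\mathcal A$ are quasi-isomorphisms
modulo $T$, hence quasi-isomorphisms. The null-homotopy commutes with $[b',\,\cdot\,]$ and so
remains a null-homotopy. Therefore $T^N$ annihilates the cohomology of $m_1^b$.\qed

\subsection{Proofs of Lemmas~\ref{mf} and~\ref{two}}
\label{mfproof}
The operations $m_j'=T^{(j-2)\alpha/2}m_j$ form another curved $A_\infty$-structure on $A[[T]]$.
Modulo $T$, it is the ring $A$ with curvature $-W$. By (ii), the coefficient of $T^r$ in each
$m'_j$ raises the excess by exactly~$r$.

\begin{proof}[Proof of Lemma~\ref{mf}]
Consider elements $b=d+\sum_{r>0}T^rb_r$, where $b_r\in\End V\otimes A$ is odd of excess $r$. Let
$\nn_j$ be the operations $m'_j$ twisted by $b$, with $c\cdot1$ added to $\nn_0$. The series
converge because $m'_j$ is divisible by $T^{(j-2)\alpha/2}$. Modulo $T$ we get the uncurved dg
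algebra with cohomology $E=E(d)$. We shall adjust $b$ so as to satisfy, for $r=1,2,\dots$ in turn,
the condition
\begin{itemize}
\item[$(*_r)$] $\nn_0\equiv0\bmod T^r$, and every class in $E$ is represented by the reduction of
an element $u$ with $\nn_1u\equiv0\bmod T^r$.
\end{itemize}
Condition $(*_1)$ always holds. Observe that $(*_r)$ implies the following:
\begin{equation}
\label{div}
\text{if }k<r\text{ and }\nn_1u\equiv T^kv\bmod T^{k+1},\text{ then }v\text{ is exact modulo }T.
\end{equation}
This is clear for $k=0$. For $k>0$, subtract from $u$ a representative as in $(*_r)$ and an element
of the image of $\nn_1$ to make $u$ divisible by $T$. This does not change $\nn_1u$ modulo $T^r$,
and division by $T$ lowers $k$.

Assume $(*_r)$ and write $\nn_0\equiv T^rw\bmod T^{r+1}$. As $\nn_1\nn_0=0$, the element $w$ is a
cocycle modulo $T$. For $u$ as in $(*_r)$, the relation
$\nn_1^2u=\pm\nn_2(\nn_0,u)\pm\nn_2(u,\nn_0)$ shows that $[w,u]$ is exact modulo $T$. So the class
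of $w$ is even, central and of excess $r$. It vanishes by (a). Changing $b_r$ by a primitive of
$w$, we achieve $\nn_0\equiv0\bmod T^{r+1}$ and keep $(*_r)$.

Now put $\delta[u]=[v]$ whenever $\nn_1u\equiv T^rv\bmod T^{r+1}$. By (\ref{div}), this is a
well-defined map $E\to E$. It is odd and of excess $r$. It is a derivation because $\nn_1$
satisfies the Leibniz rule for $\nn_2$ modulo $T^{r+1}$. By (b), $\delta$ is the commutator with
the class of an odd cocycle of excess $r$. Subtract this cocycle from $b_r$. Then $\nn_0$ is still
divisible by $T^{r+1}$ and $\delta$ becomes zero, which gives $(*_{r+1})$.

In the limit $\nn_0=0$, so $T^{\alpha/2}b$ solves (\ref{mc}) with $\kappa=-T^\alpha c$. By (iii),
$T^N\cdot1$ lies in the image of $\nn_1$ for some $N$. Now (\ref{div}) gives $1=0$ in~$E$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{two}]
Take $\kk=\F_2$ and $R=\F_2[H]$. As $H$ is the fundamental group of a closed aspherical manifold,
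the trivial module $\F_2$ has a finite free resolution $(C_*,d_0)$ over $R$ with $C_0=R$. The
central element $W$ annihilates this module. Hence there are higher homotopies $d_i$ of homological
degree $2i-1$ such that $d=\sum_{i\ge0}d_i$ satisfies $d^2=W$. (The construction in
\cite[\S7]{Ei} uses only that $W$ is central and that negative Ext groups vanish.)

Filter $(\End_RC_*,[d,\,\cdot\,])$ by homological degree. We get a multiplicative spectral sequence
starting from $\HH^*(H;\F_2)$, whose differentials have degrees $-1,-3,\dots$. Let $I\subset R$ be
the augmentation ideal. Since $d_0d_1(1)=W$, the first differential $\HH^1\to\HH^0$ is evaluation
on the class of $W$ in $I/I^2=\HH_1(H;\F_2)$, that is, on $\sum n_g[g]$. Suppose this class is
zero. Then all differentials vanish on $\HH^1$, hence everywhere, and the cohomology is non-zero.
(Compare \cite{Bu} and \cite{BC}.) This cohomology is a direct summand of $E(d)$, because $R$ is a
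direct summand of the $R$-bimodule $\F_2[\pi]$. This contradicts Lemma~\ref{mf}.
\end{proof}

\subsection{Fundamental groups}
\label{groups}
From now on $n=4$. The group $\pi$ is torsion-free, so $\Delta$ is abelian by B.\,H.~Neumann's
theorem. Put $\pi'=\Ker\nu$ and $\Delta_1=\{z\in\Delta\mid\nu(z)=1\}$. The set $\Delta_1$
contains the support of $W$ and so is not empty. For $z\in\Delta_1$, the centraliser of $z$ has
finite index in $\pi$ and is the product of $\langle z\rangle$ with a finite index subgroup of
$\pi'$. It follows that $\pi'$ is an orientable Poincar\'e duality group of dimension three
(see \cite[Ch.~1]{Hi}).

\begin{lem}
\label{tri}
One of the following holds.
\begin{itemize}
\item[(I)] $\Delta_1$ contains a central element, and so $\pi=\Z\times\pi'$.
\item[(II)] $\Delta\cong\Z^2$ has a basis $x,y\in\Delta_1$. The group $\Gamma=\pi/\Delta$ is a
cocompact discrete group of isometries of the Euclidean or hyperbolic plane. It contains
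orientation reversing elements but no reflections. These elements exchange $x$ and $y$, and the
others fix them.
\item[(III)] $\pi$ is a Bieberbach group and $\Delta_1$ contains no central element.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that neither (I) nor (III) holds, so that $\pi$ is not virtually abelian. The ratio of two
distinct conjugates of $z\in\Delta_1$ is a non-trivial element of $\Delta\cap\pi'$. Let $\pi''$ be
its centraliser in $\pi'$, a subgroup of finite index. By Bowditch's theorem \cite{Bo}, a
three-dimensional Poincar\'e duality group with an infinite cyclic normal subgroup is the group of a
closed Seifert manifold. This applies to $\pi''$. As $\pi''$ is not virtually abelian, its elements
with finite conjugacy classes are the powers of the regular fibre \cite{Sc}. Hence
$\Delta\cap\pi'$ is infinite cyclic, with a generator~$w$.

Bowditch's theorem now applies to $\pi'$. Its regular fibre generates a characteristic subgroup,
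so it lies in $\Delta$ and equals $w^{\pm1}$. Thus $\Gamma=\pi'/\langle w\rangle$ is the orbifold
group of the base. Since $\pi'$ is orientable, an element inverts $w$ exactly when it reverses the
orientation of the plane. A reflection in $\Gamma$ would therefore lift to an element of order two,
which is impossible. Finally, $\pi$ acts on the affine line $\Delta_1=\{zw^j\}$ with finite orbits
and without fixed points. So it acts through the reflection exchanging two adjacent points $x$
and~$y$.
\end{proof}

\subsection{Multiple fibres}
\label{cone}

\begin{lem}
\label{free}
In case\/ {\rm(II)}, the group $\Gamma$ is torsion-free.
\end{lem}

\begin{proof}
Suppose that $\Gamma$ has torsion. The excess takes equal values on $x$ and $y$ and vanishes on the
support of $W$. So it vanishes on $\Delta$ and descends to $\Gamma$. If $\Gamma$ is hyperbolic, all
its non-trivial conjugacy classes are infinite. If it is Euclidean, it is the group of the
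projective plane with two cone points of order two, and its abelianisation is finite.
In both cases,
\begin{equation}
\label{icc}
\text{elements of $\Gamma$ with non-zero excess have infinite conjugacy classes.}
\end{equation}

{\it Step 1: the form of $W$.} Let $\pi^+$ be the centraliser of $\Delta$. Conjugation by an element
of $\pi^+$ multiplies the basis elements of $A$ indexed by $\Delta$ by a character
$\Delta\to\{\pm1\}$. This character is trivial on the support of $W$. The support contains a pair
$x^{1+j}y^{-j}$, $x^{-j}y^{1+j}$, which generates $\Delta$ modulo squares. So the character is
trivial, and we may choose the sign of $y\in A$ so that all elements outside $\pi^+$ exchange $x$
and $y$ in~$A$. Then $s=x+y$ and $h=xy$ are central, and $A$ is a free module over
$\Z[s,h^{\pm1}]$. The potential is a symmetric Laurent polynomial in $x,y$, homogeneous of degree
one. Hence
$$
W=s\,f(s^2/h)
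$$
for a non-zero polynomial $f$ with integer coefficients.

\smallskip
{\it Step 2: central factorisations.} Let $\kk$ be $\Z$ or $\C[z]$, and put $R=\kk[s,h^{\pm1}]$.
Let $d$ be a matrix factorisation with entries in $R$, and let $E_0$ be the cohomology of
$(\End V\otimes_\kk R,[d,\,\cdot\,])$. {\it If no non-zero odd element of $E_0$ commutes with all
even elements, then $E_0=0$.}

Indeed, $E=E(d)=E_0\otimes_R(\kk\otimes A)$ is a direct sum of summands $E_\sigma$ indexed by
$\sigma\in\Gamma$. The summand $E_\sigma$ has excess $\eps(\sigma)$, and conjugation by $g\in\pi$
takes it to $E_{g\sigma g^{-1}}$. So condition (a) of Lemma~\ref{mf} follows from~(\ref{icc}).

Let $\delta$ be an odd derivation of positive excess. Its restriction to the finitely generated
$\kk$-algebra $E_0$ is a finite sum of derivations $\delta_\sigma:E_0\to E_\sigma$ with
$\eps(\sigma)>0$. Applying $\delta$ to the identity $gu=ug$ for $u\in E_0$ and $g\in\pi$, we get
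$$
\delta(u)-g\,\delta(u)\,g^{-1}=[\delta(g)g^{-1},u].
$$
Thus the finite set of those $\sigma$ for which $\delta_\sigma$ is not inner is invariant under
conjugation. It is empty by (\ref{icc}). After subtracting an inner derivation we have
$\delta(E_0)=0$. Then for $g\in\pi$ the odd element $\delta(g)$ commutes with the even part of
$E_0$. Expanding it in an $R$-basis of $\kk\otimes A$, we see that it is zero. This proves (b).
By Lemma~\ref{mf}, $E=0$ and hence $E_0=0$.

\smallskip
{\it Step 3: $f(0)\ne0$.} In $R_0=\C[s,h^{\pm1}]$, the potential is a unit times a product
$\prod p_i^{m_i}$, where each $p_i$ is $s$ or $s^2-c_ih$ with $c_i\ne0$. The curves $\{p_i=0\}$ are
smooth and disjoint. Let $k$ be a common multiple of the $m_i$. The normalisation $R'$ of
$R_0[z]/(z^k-W)$ is a free $R_0$-module with basis $z^j/\prod p_i^{\lfloor jm_i/k\rfloor}$,
$0\le j<k$. Let $\Theta$ be the matrix of multiplication by $z$ in this basis. The blocks
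$$
\Theta-z\qquad\text{and}\qquad\Theta^{k-1}+z\Theta^{k-2}+\dots+z^{k-1}
$$
define a factorisation $d$ of $W-z^k$ over $\kk=\C[z]$. The cokernel of the first block is $R'$.

The algebra $E_0$ is a finite $R$-module supported at the singular points of the surface
$\{z^k=W\}$. In the completed local ring $\mathcal O$ of $R$ at such a point we have $W=\rho^m$,
where $\rho$ is a local coordinate and $m\ge2$ divides $k$. The surface has $m$ smooth branches
$\{z^{k/m}=\zeta\rho\}$ with $\zeta^m=1$, and $R'$ becomes the direct sum of their local rings. By
\cite[\S6]{Ei}, $d$ becomes a direct sum of $m$ factorisations of rank one, up to a contractible
summand. Each of them is a pair $(\varphi,\psi)$ of coprime non-units, and its endomorphism
algebra $\mathcal O/(\varphi,\psi)$ is non-zero and purely even. An odd element commuting with the
projections onto these summands must therefore vanish.

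This holds at every point, so Step~2 gives $E_0=0$. Hence there are no singular points, and all
$m_i$ are equal to one. In particular, $f(0)\ne0$.

\smallskip
{\it Step 4: $f(0)=\pm1$.} Take $\kk=\Z$ and the factorisation of rank one with blocks $s$ and
$f(s^2/h)$. These form a regular sequence by Step~3. So $E_0=\Z[h^{\pm1}]/(f(0))$ is purely even,
and it vanishes by Step~2.

\smallskip
{\it Step 5: a cone point.} Consider a point of the plane whose stabiliser in $\Gamma$ has order
$r\ge2$. Let $H\subset\pi^+$ be the preimage of this cyclic group. The group $H\cap\pi'$ is
torsion-free and virtually cyclic, so $H=\langle x\rangle\times\langle\gamma\rangle$ with
$\gamma^r=yx^{-1}$. Choose a prime $p$ dividing $r$ and let $\kk=\overline\F_p$. The span of $H$
in $\kk\otimes A$ is the commutative ring $R=\kk[x^{\pm1},\gamma^{\pm1}]$. In this ring
$s=x(1\pm\gamma^r)$, and $1\pm\gamma^r$ is a $p$-th power. Let $\gamma_0$ be one of its roots. Put
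$$
\varphi=\gamma-\gamma_0,\qquad\psi=W/\varphi,
$$
and let $d$ be the factorisation $(\varphi,\psi)$. Both $\varphi$ and $\psi$ vanish at
$\gamma=\gamma_0$. So the identity is not exact in $\End V\otimes_\kk R$.

As an $R$-bimodule, $\kk\otimes A$ is the direct sum of the spans of the double cosets $HgH$, and
$E(d)$ splits accordingly. In particular, $E(d)\ne0$. If $g\notin H$, then $g$ moves our point.
Since there are no reflections, $H\cap gHg^{-1}=\Delta$, and the span of $HgH$ is
$R\otimes_{\kk[\Delta]}gR$. The corresponding complex is thus a tensor product over $\kk[\Delta]$
in which one factor is $d$, viewed as a factorisation over $\kk[\Delta]$. Its cokernel is
$R/\varphi=\kk[\Delta]/(s)$. By Step~4, the elements $s$ and $f(s^2/h)$ generate the unit ideal.
Hence this cokernel is projective over $\kk[\Delta]/(W)$, and $d$ is contractible over
$\kk[\Delta]$ (see \cite[\S6]{Ei}).

So only the double coset $H$ contributes to $E(d)$. The excess vanishes on $H$, because $\Delta$
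has finite index in it. Thus $E(d)$ is non-zero and concentrated in excess zero, contrary to
Lemma~\ref{mf}.
\end{proof}

\subsection{Flat manifolds. Proof of the main theorem}
\label{mainproof}
We go through the cases of Lemma~\ref{tri}. Case (I) is the first alternative of the theorem.

In case (II), Lemma~\ref{free} shows that $\Gamma$ is the group of a closed non-orientable surface
$\Sigma$. The $\Gamma$-module $\Delta$ is induced from the group of the orientation covering
$\widetilde\Sigma$. By Shapiro's lemma, the extension $\pi$ is classified by an integer
$e\in\HH^2(\widetilde\Sigma;\Z)$, and it is the fundamental group of $M(\Sigma,e)$. The homomorphism
$\nu:\Delta\to\Z$ extends to $\pi$, so it takes the extension class to zero in
$\HH^2(\Sigma;\Z)=\Z/2$. The induced map $\HH^2(\widetilde\Sigma;\Z)\to\HH^2(\Sigma;\Z)$ is the
transfer, which is onto. Hence $e$ is even.

In case (III), $\Delta\cong\Z^4$ is the translation lattice, which we write additively. The
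holonomy group $\Phi=\pi/\Delta$ acts on $\Delta_1$ without fixed points. Since $\pi=\pi'\Delta$,
the group $\pi'$ belongs to an orientable flat $3$-manifold with lattice $\Delta\cap\pi'$ and the
same holonomy $\Phi$. So $\Phi$ is either cyclic of order $k\in\{2,3,4,6\}$ or isomorphic to
$(\Z/2)^2$ (see \cite[Ch.~8]{Hi}). The parity of the coefficients $n_g$ is constant on the orbits
of~$\Phi$.

\smallskip
{\it Cyclic holonomy.} Here $\pi'=\Pi\rtimes\langle g\rangle$, where $g$ acts on $\Pi\cong\Z^2$ by a
rotation of order $k$, and $\Delta\cap\pi'=\Pi\oplus\Z g^k$. Fix $z\in\Delta_1$. The element
$g(z)-z$ is annihilated by $1+g+\dots+g^{k-1}$ and so lies in $\Pi$. Therefore
$$
\pi=(\Pi\oplus\Z z)\rtimes\langle g\rangle,
$$
and $g$ rotates the plane lattice $z+\Pi$ about a point that is not in this lattice. For $k=6$ there
is no such rotation.

For $k=2$, the centre is the midpoint of a primitive segment with ends $x$ and $y$. Complete $x,y$
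to a basis of $\Pi\oplus\Z z$ by an element $u\in\Pi$. Then $\pi$ is the semidirect product of
$\langle x,y\rangle$ and the Klein bottle group $\langle u,g\rangle$, which is the group
of $M(K^2,0)$.

For $k=3$, the centre is that of a basic triangle. Its vertices form a basis of $\Pi\oplus\Z z$,
and we get $F_3$. For $k=4$, the centre is that of a basic square, and we get $F_4$. In this last
case $\Phi$ acts freely on $\Delta_1$, and the sum of the orbit of $u\in\Delta_1$ is
$2(u+g^2(u))\in2\Delta$. If $L$ is monotone, this contradicts Lemma~\ref{two} with $H=\Delta$.

\smallskip
{\it Holonomy $(\Z/2)^2$.} Here $\pi'$ is the Hantzsche--Wendt group. It is generated by screw
motions $g_1,g_2,g_3$ whose linear parts are the half-turns about the coordinate axes, and the
elements $e_i=g_i^2$ form a basis of its lattice. We have $b_1(\pi)=1$, so $\eps=0$. The group
$\Phi$ fixes a unique point $o\in\Delta\otimes\Q$ with $\nu(o)=1$. For $z\in\Delta_1$, the
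differences $g_j(z)-z$ are lattice vectors, so $z-o$ has coordinates in $\frac12\Z$. We can thus
choose $z$ so that
$$
2o=2z+\textstyle\sum_{i\in I}e_i,\qquad\varnothing\ne I\subset\{1,2,3\}.
$$
An orbit in $\Delta_1$ has two or four elements, and its sum is $2o$ or $4o$ respectively. In
particular, $\sum n_g$ is even.

If $|I|\ge2$, every orbit has four elements and its sum lies in $2\Delta$. This contradicts
Lemma~\ref{two} with $H=\Delta$. If $|I|=1$, say $I=\{1\}$, take $H=\langle\Delta,g_1\rangle$.
The element $g_1$ commutes with $z$ and inverts $e_2$ and $e_3$. So $H$ is the group of a
$T^2$-bundle over $T^2$ in which $\HH^1(\,\cdot\,;\F_2)$ restricts onto the fibre. By the
Leray--Hirsch theorem, $\HH^*(H;\F_2)$ is generated in degree one. The element $2o$ equals
$z^2g_1^2$ in $H$ and so vanishes in $\HH_1(H;\F_2)$. This again contradicts Lemma~\ref{two}.

\smallskip
The group $\pi$ is therefore on the list in every case, and it determines the homotopy type of $L$.
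The group of $F_4$ arises only for $k=4$. Indeed, among the other groups on the list, the only
Bieberbach group with holonomy $\Z/4$ is a product with abelianisation $\Z^2\oplus\Z/2$, whereas
$\HH_1(F_4;\Z)=\Z^2$. So $F_4$ is excluded in the monotone case.\qed

\begin{rem}[Flat $4$-manifolds]
There are $27$ closed orientable flat $4$-manifolds \cite[Ch.~8]{Hi}, and homotopy equivalent ones
are diffeomorphic. By the theorem, exactly eight have monotone Lagrangian embeddings into $\R^8$:
the six products $S^1\times Y$, the manifold $M(K^2,0)$, and $F_3$. Eighteen have no Lagrangian
embedding at all. The remaining one is $F_4$.
\end{rem}

\begin{rem}[$F_4$ and the Klein bottle]
\label{klein}
The undecided case is tied to the theorem of~\cite{N}. For $S^3\subset\C^2$, the points and
covectors
$$
(e^{i\beta_1}\cos\theta,\ e^{i\beta_2}\sin\theta),\qquad
(-e^{i\beta_1}\sin\theta,\ e^{i\beta_2}\cos\theta)
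$$
form a Lagrangian $3$-torus in $T^*S^3$. The orientation reversing isometry
$(z_1,z_2)\mapsto(z_2,\bar z_1)$ preserves this torus and cyclically permutes the four periods of
$(\theta,\beta_1,\beta_2)$ proportional to $(1,\pm1,\pm1)$. Passing to mapping tori gives a
Lagrangian embedding $F_4\hookrightarrow T^*K^4$. Thus $F_4$ would be Lagrangian in $\R^8$ if the
Klein bottle $K^4$ were. The latter is ruled out in \cite{N} by a linking number argument, for which
we have no analogue in the case of~$F_4$.
\end{rem}

\begin{rem}[Comparison with earlier constructions]
Curved algebras attached to non-exact Lagrangians originate in \cite{FOOO}. Sheaf-theoretic versions
based on doubling are due to Ike and Kuwagaki~\cite{IK}; see also \cite{AI} and \cite{KPS}.
Proposition~\ref{def} is a variant of these, with coefficients in the universal local system over
$\Z$. One expects $W$ to count holomorphic discs of Maslov index two, but this is not used. For
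monotone Lagrangians, the universal cover and local systems of higher rank were used by
Damian~\cite{Da} and Konstantinov~\cite{Ko}. In the absence of monotonicity the product of $A$ may
be deformed before the curvature appears, which is the reason for the rescaling in \S\ref{mfproof}
and for the hypotheses of Lemma~\ref{mf}.
\end{rem}

\end{document}
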